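\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\fR}{{\mathfrak R}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Gm}{\widehat{\mathbb G}_m}
\newcommand{\QQl}{\overline{\mathbb Q}_\ell}
\newcommand{\EE}{\overline E}
\newcommand{\tors}{{\rm tors}}
\DeclareMathOperator{\Aut}{Aut}
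\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spm}{Spm}
\DeclareMathOperator{\Stab}{Stab}

\begin{document}

\title[Invariant subvarieties of formal groups]{Invariant subvarieties of $\ell$-divisible formal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14L05, 14G22}

\begin{abstract}
We classify the Zariski closed subsets of the generic fibre of an $\ell$-divisible formal group which are invariant under an arbitrary family of isogenies. In particular, the invariant subsets of one isogeny are all quasi-linear precisely when none of its eigenvalues is a root of unity. As applications we obtain the Manin--Mumford and Tate--Voloch properties for all these formal groups, and a description of $\ell$-adic jumping loci with no condition on weights.
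\end{abstract}

\maketitle

\section{Introduction}

\noindent
Esnault and Kerz prove in \cite[Thm.~1.7]{EK21} that a Zariski closed set of $\ell$-adic characters is a finite union of torsion translates of subtori, provided it is invariant under a semi-simple automorphism whose eigenvalues have a common complex absolute value different from $1$. In this note we determine the invariant closed subsets with no assumption on the automorphism. It may even be replaced by any family of isogenies, and the group of characters by any formal group of finite height. We first state three consequences. The classification itself is in Section~\ref{ss:main}.

Let $E$ be a complete discretely valued field of characteristic zero with perfect residue field of characteristic $\ell$, and let $\EE$ be an algebraic closure. A {\it formal group} means a commutative formal Lie group $\sG=\Spf R$ of finite height, where $R=\sO_E[[X_1,\ldots,X_b]]$. We replace $E$ by a finite extension whenever convenient, and homomorphisms may be defined over such an extension. We write
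\[
G=\sG(\EE),\qquad V=\Lie(\sG)\otimes_{\sO_E}\EE,
\]
and similarly $G_0,V_0$ for a formal group $\sG_0$, and so on. The group $G$ is written additively. It is the maximal spectrum of $\fR=R\otimes_{\sO_E}\EE$, and the words closed, connected and irreducible, applied to subsets of $G$, refer to the resulting Zariski topology. A {\it formal torus} is a power of $\Gm$.

\subsection{Quasi-linearity}

A subset of $G$ is {\it quasi-linear} if it is a finite union of sets $\mu+H$, with $\mu$ a torsion point and $H$ a connected closed subgroup. The setting of \cite{EK21} is the formal torus $\sG=\Spf\Z_\ell[[\pi]]$, where $\pi$ is a free $\Z_\ell$-module of finite rank. There $G=\Hom_{\rm cont}(\pi,\QQl^\times)$, and our definition agrees with \cite[Def.~3.3]{EK21} by Proposition~\ref{prop:subgroups}.

\begin{thm}\label{thm:ql}
For an isogeny $\sigma\colon\sG\to\sG$ the following are equivalent.
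\begin{itemize}
\item[(1)] No eigenvalue of $\sigma$ on $V$ is a root of unity.
\item[(2)] Every closed subset $S\subset G$ with $\sigma(S)=S$ is quasi-linear.
\end{itemize}
\end{thm}

Corollary~\ref{cor:groups} gives the corresponding criterion for a group of automorphisms.

\begin{rmk}
For formal tori, (2) was known in the following cases: for multiplication by a power of $\ell$ by de Jong \cite[Prop.~1.2]{deJ00}, for invertible homotheties of infinite order, see \cite{Ser18}, and for semi-simple automorphisms which are pure of non-zero weight by \cite[Thm.~1.7]{EK21}. Recently Li \cite[Thm.~1.1]{Li26} treated $\sigma={\rm diag}(\ell^{t_1},\ldots,\ell^{t_b})$ with all $t_i>0$, and applied this to a semi-simple Frobenius with several weights of the same sign. Theorem~\ref{thm:ql} allows Jordan blocks, weights of both signs, and any multiplicative relations among the eigenvalues. Over a field of characteristic $\ell$, the analogue for automorphisms is Chai's rigidity theorem \cite{Cha08}. We use none of these results.
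\end{rmk}

\subsection{Torsion points}

Because Theorem~\ref{thm:ql} involves no weights, it applies to automorphisms built from the local Galois group of $E$. This gives the following.

\begin{thm}\label{thm:mm}
Let $S\subset G$ be the zero set of $f_1,\ldots,f_k\in R$.
\begin{itemize}
\item[(1)] {\rm [Manin--Mumford]} The closure of the set of torsion points of $S$ is quasi-linear.
\item[(2)] {\rm [Tate--Voloch]} There is an $\epsilon>0$ such that $\max_i|f_i(x)|\ge\epsilon$ for all torsion points $x\notin S$.
\end{itemize}
\end{thm}

\begin{rmk}
Serban studied these statements for products of one-dimensional formal groups in \cite{Ser18}. For general $\sG$ he showed that only finitely many torsion points come close to $S$, unless $S$ contains a torsion translate of a subgroup of positive dimension \cite{Ser20}, \cite[Thm.~1.1]{Ser21}. He asks in \cite[Question~3.1]{Ser20} for which $\sG$ finitely many such translates account for all but finitely many of these points. By Theorem~\ref{thm:mm} this is so for every $\sG$.
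\end{rmk}

\subsection{Jumping loci}

Let $X$ be a connected separated scheme of finite type over $\overline{\mathbb F}_p$, with $p\ne\ell$. Let $\pi$ be the maximal torsion free abelian pro-$\ell$ quotient of $\pi_1(X)$ and let $\sG=\Spf\Z_\ell[[\pi]]$. A point $s\in G$ defines a rank one local system $\sL_s$, and $V=H^1(X,\QQl)$. Let $W_0G\subset G$ be the subtorus whose Lie algebra is the weight zero part of $V$. A complex $\sF\in D^b_c(X,\QQl)$ is {\it arithmetic} if its isomorphism class is fixed by a power of Frobenius.

\begin{thm}\label{thm:jump}
For $\sF$ arithmetic, every irreducible component of
\[
\Sigma^i(\sF,j)=\{s\in G\mid \dim H^i(X,\sF\otimes\sL_s)>j\}
\]
has the form $\mu+H+Z$, where $\mu$ is a torsion point, $H$ is a subtorus and $Z$ is a closed subset of $W_0G$.
\end{thm}

\begin{rmk}
Quasi-linearity of the jumping loci is \cite[Thm.~6.2]{EK21} for a single non-zero weight, and \cite[Thm.~1.3]{Li26} for several non-zero weights. Both allow more general ground fields. What is new in Theorem~\ref{thm:jump} is that weight zero may occur.
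\end{rmk}

\subsection{Main Theorem}\label{ss:main}

Let $\log\colon G\to V$ be the logarithm. The finite-dimensional $\Q_\ell$-algebra $\End^0(\sG)=\End(\sG)[1/\ell]$ acts faithfully on $V$. For an irreducible closed subset $S\subset G$ we define its {\it group of symmetries}
\[
\Gamma_S=\{\gamma\in\End^0(\sG)^\times\mid\gamma(\log S)=\log S\}.
\]
It contains every isogeny $\sigma$ with $\sigma(S)=S$. Our aim is to describe the pair $(S,\Gamma_S)$.

We first remove the linear part of $S$. Let $H_S$ be the identity component of $\Stab(S)=\{g\in G\mid g+S=S\}$. Let $\langle S\rangle$ be the identity component of the smallest closed subgroup containing $S$. Then $S-\mu\subset\langle S\rangle$ for some torsion point $\mu$, and $\langle S\rangle/H_S$ is the group of points of a formal group $\sG_S$, see Section~\ref{sec:formal}. We call the image of $S-\mu$ in this quotient the {\it core} of $S$. The set $S-\mu$ is the full preimage of the core, and symmetries of $S$ induce symmetries of the core.

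An irreducible closed subset is {\it primitive} if its stabilizer is finite and it lies in no proper closed subgroup. Cores are primitive, so it is enough to study primitive subsets. One might expect them to have only finitely many symmetries. This is false.

\begin{ex}\label{ex:helix}
Let $\alpha\in1+\ell^2\Z_\ell$ with $\alpha\ne1$. In multiplicative coordinates on $\Gm^3$ set
\[
S=\{x_2=\alpha,\ x_3=\exp(\ell^2x_1)\},\qquad
\sigma(x_1,x_2,x_3)=(x_1x_2,\,x_2,\,x_3^\alpha).
\]
The curve $S$ is closed because $\exp(\ell^2x_1)\in\Z_\ell[[x_1-1]]$. Its stabilizer is trivial and $\log S$ spans $V$, so it is primitive. The automorphism $\sigma$ preserves $S$ and acts on it by $x_1\mapsto\alpha x_1$, which has infinite order.
\end{ex}

This curve is an orbit of $\Gm$, acting by translation on $x_1$ and linearly on $\log x_3$. We show that every primitive subset with infinitely many symmetries arises from an action of this kind.

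\begin{defn}\label{def:helicoid}
Let $\sG_0,\sG_1$ be formal groups and let $\sT$ be a formal torus. Let $j\colon\sT\to\sG_0$ be a homomorphism. Let $U\subset V_1$ be a subspace and let $r\colon T\to\GL(U)$ be a direct sum of characters $\sT\to\Gm$. Assume that $j$ and $r$ have finite kernels on $T$. Then $T$ acts on $G_0\times U$ by the {\it screw motions}
\[
t*(x,y)=(x+j(t),\,r(t)y).
\]
Let $B_1\subset V_1$ be the closed polydisc of radius $|\ell|^2$. A closed subset $S\subset G_0\times G_1$ is a {\it helicoid} for $\sT$ if
\[
S=\{(x,\exp y)\mid(x,y)\in S^\flat\}
\]
for a $T$-stable subset $S^\flat\subset G_0\times(U\cap B_1)$ whose second coordinates span $U$. We let $T$ act on $S$ through the bijection $S^\flat\to S$.
\end{defn}

\begin{thm}[Main Theorem]\label{thm:main}
Let $S\subset G$ be primitive. Then $\Gamma_S$ is compact. There is an isogeny $\phi\colon\sG\to\sG_0\times\sG_1$ such that $\phi(S)$ is a helicoid for a formal torus $\sT$. Moreover there are an open subgroup $\Gamma'\subset\Gamma_S$, which $\phi$ carries into $\Aut(\sG_0)\times\Aut(\sG_1)$, and an injective homomorphism $c\colon\Gamma'\to T$, such that:
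\begin{itemize}
\item[(1)] each $\gamma\in\Gamma'$ acts on $\phi(S)$ as the screw motion $c(\gamma)$;
\item[(2)] $(\gamma-1)(\gamma'-1)=0$ on $\sG_0$ for all $\gamma,\gamma'\in\Gamma'$;
\item[(3)] the elements of $\Gamma'$ are semi-simple on $V_1$ and have no common non-zero fixed vector there.
\end{itemize}
\end{thm}

The case of finite $\Gamma_S$ is the case $\sT=\sG_1=0$. Corollary~\ref{cor:finite} shows that a symmetry of infinite order needs both features of Example~\ref{ex:helix}: a Jordan block for a root of unity, and an eigenvalue which is not a root of unity.

\begin{rmk}
Conversely, helicoids give invariant subsets. Let $S$ be a helicoid and let $t\in T$ be such that $r(t)$ is induced by an automorphism $\gamma_1$ of $\sG_1$. Then $S\times\{j(t)\}\subset G_0\times G_1\times G_0$ is invariant under $(x,x',z)\mapsto(x+z,\gamma_1x',z)$.

The model for Theorem~\ref{thm:main} is the classification by Pink and Roessler \cite{PR04} of the subvarieties of a semi-abelian variety which are invariant under an isogeny. In characteristic zero a power of the isogeny is the identity on the quotient of such a subvariety by its stabilizer, so helicoids have no counterpart there.
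\end{rmk}

Here is an outline of the proof. Galois descent shows that $\Gamma_S$ is a compact $\ell$-adic Lie group. As in \cite{EK21} we pass to logarithmic coordinates, in which an element $\xi$ of its Lie algebra becomes a linear vector field tangent to $S$. Tangency is a linear relation among the coordinates of $\log$, with bounded functions as coefficients. The classical argument of Ostrowski and Kolchin \cite{Kol68} on such relations shows that $\xi\circ\log$ is a quotient of bounded functions on $S$, and then that it is bounded. This produces the factor $\sG_1$.

Next we continue the flow of $\xi$ analytically to all times. The monodromy of this continuation consists of torsion points which preserve $S$, and modulo the monodromy the flow is constant by Liouville's theorem. This use of monodromy is in the spirit of proofs of theorems of Ax--Lindemann type. We use it once to show that the Lie algebra is commutative, and a second time to construct $\sT$.

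Theorem~\ref{thm:mm} is deduced from Theorem~\ref{thm:ql} by the companion matrix method of Hrushovski \cite{Hru01} and Pink--Roessler \cite{PR04}. Scanlon \cite{Sca99} applied the same circle of ideas to the Tate--Voloch problem for semi-abelian varieties.

\section{Formal groups}\label{sec:formal}

\subsection{Basics}

By Weierstrass preparation the ring $\fR$ is noetherian and Jacobson, see \cite[Prop.~A.2.2.3]{GL96} for $\EE=\QQl$. Its elements are bounded analytic functions on the open unit polydisc $G$. Analytic always means rigid analytic, over a finite extension of $E$ unless we say otherwise. Finite morphisms, for instance isogenies, induce closed maps which preserve the dimension of closed subsets.

The logarithm is an analytic homomorphism. Its differential is invariant, so it has coefficients in $R$. It follows that $\log$ maps the closed polydisc of radius $|\ell|^2$ in $G$ isomorphically onto the closed polydisc $B\subset V$ of the same radius, and that the inverse satisfies
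\begin{equation}\label{eq:exp}
\exp(\ell^2Y)\in\ell^2\sO_E\langle Y_1,\ldots,Y_b\rangle^b.
\end{equation}
Every closed polydisc of radius $<1$ in $G$ is mapped into $\exp B$ by a power of $\ell$. As $G$ is divisible, we get an exact sequence
\begin{equation}\label{eq:log}
0\to G_\tors\to G\xrightarrow{\log}V\to0,
\end{equation}
where $G_\tors=T_\ell\sG\otimes\Q_\ell/\Z_\ell$ is countable. The group $\sG(E)$ of points with coordinates in $E$ lies in a polydisc of radius $<1$. Hence
\begin{equation}\label{eq:rational}
\sG(E)_\tors\text{ is finite},\quad\log\sG(E)\text{ is bounded},\quad\bigcap_n\ell^n\sG(E)=0.
\end{equation}
The torsion points are dense in $G$, because $R$ is the limit of the rings of the finite flat group schemes $\sG[\ell^n]$, whose generic fibres are reduced.

\subsection{Charts}\label{ss:charts}

Let $S\subset G$ be an irreducible closed subset of dimension $d$. Let $P\subset\fR$ be its ideal and let $K$ be the field of fractions of $\fR/P$. We take $E$ so large that $P\cap R$ generates $P$, and we set $A=R/(P\cap R)$.

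The excellent Jacobson domain $A[1/\ell]$ has a regular closed point $s_\circ$, which we may assume to be $E$-rational. Near $s_\circ$ the ideal $P$ is generated by $b-d$ elements with independent differentials. By the implicit function theorem, a small $\ell$-adic neighbourhood $D$ of $s_\circ$ in $S$ is a closed polydisc over $E$, on which these differentials remain independent. Its coordinates $z_1,\ldots,z_d$ can be chosen among the $X_i-X_i(s_\circ)$. We call $D$ a {\it chart} of $S$. Expansion at $s_\circ$ embeds $K$ into the field of fractions of $\EE[[z_1,\ldots,z_d]]$. By Cramer's rule and the chain rule, $K$ is stable under the derivations $\partial/\partial z_i$.

Let $\tilde A$ be the normalization of $A$. It is a complete local domain, finite over $A$. Let $\tilde S$ be the rigid generic fibre of $\Spf\tilde A$. By \cite[Lem.~7.1.9, Thm.~7.4.1]{deJ95}, the points of $\tilde S$ are the maximal ideals of $\tilde A[1/\ell]$, with the same completed local rings, and $\tilde A$ is the ring of analytic functions on $\tilde S$ bounded by $1$. So $\tilde S$ is normal and connected. On a normal connected rigid space the {\it identity theorem} holds: a function which vanishes on a non-empty admissible open subset is zero \cite[Lem.~2.1.4]{Con99}. The space $\tilde S$ maps onto $S$ and contains $D$ as an open subspace. All this remains true after enlarging $E$.

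\begin{lem}\label{lem:chart}\mbox{}
\begin{itemize}
\item[(1)] An analytic function on $G$ which vanishes on a non-empty $\ell$-adically open subset of $D(E)$ vanishes on $S$.
\item[(2)] Given countably many closed subsets of $G$ which do not contain $S$, the points of $D(E)$ outside their union are $\ell$-adically dense in $D(E)$.
\end{itemize}
\end{lem}

\begin{proof}
In (1) the function vanishes on the polydisc $D$, hence on $\tilde S$. Part (2) follows from (1) and Baire's theorem for the complete metric space $D(E)$.
\end{proof}

For formal groups $\sG_0=\Spf R_0$ and $\sG_1$, we give $G_0\times V_1$ the Zariski topology of the polynomial ring $\fR_0\otimes_{\EE}{\rm Sym}(V_1^\vee)$. For $S\subset G_0\times\exp B_1$ we write $S^\flat=({\rm id}\times\log)(S)$.

\begin{prop}\label{prop:bounded}
Let $S\subset G_0\times G_1$ be irreducible and closed, with projections $p_0,p_1$. Assume that the coordinates of $y=\log\circ p_1$, restricted to a chart $D$, lie in $K$. Then for $n\gg0$ the set $S'=\ell^nS$ is contained in $G_0\times\exp B_1$. Moreover $(S')^\flat$ is closed in $G_0\times V_1$ and has finite fibres over $G_0$.
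\end{prop}

\begin{proof}
After enlarging $E$, a coordinate $y_i$ of $y$ satisfies $a'y_i=a$ on $D$, with $a,a'\in A$ and $a'\ne0$. This equation holds on $\tilde S$ by the identity theorem. Since $y_i$ is analytic on all of $\tilde S$, the element $a'$ divides $a$ in the completion of $\tilde A[1/\ell]$ at every maximal ideal. So it divides $a$ in $\tilde A[1/\ell]$, and $y_i\in\tilde A[1/\ell]$.

Take $n$ such that $\ell^ny_i\in\ell^2\tilde A$ for all $i$ and $\ell^np_1(D)\subset\exp B_1$. By \eqref{eq:exp}, the coordinates of $\exp(\ell^ny)$ lie in $\ell^2\tilde A$. They agree with those of $\ell^np_1$ on $D$, hence everywhere. This proves the first assertion.

The morphism $(\ell^np_0,\ell^np_1)\colon\Spf\tilde A\to\sG_0\times\sG_1$ is finite, and its second component vanishes modulo $\ell$. By Nakayama's lemma for complete rings, its first component makes $\tilde A$ a finite $R_0$-algebra. The set $(S')^\flat$ is the image of $\Spm(\tilde A\otimes_{\sO_E}\EE)$ under $(\ell^np_0,\ell^ny)$. So it is closed, with finite fibres over $G_0$.
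\end{proof}

\subsection{Closed subgroups}

Translations and inversion are homeomorphisms of the noetherian space $G$. As for algebraic groups, it follows that the closure of a subgroup is a subgroup, and that the stabilizer of a closed subset is closed. It also follows that the identity component $N^\circ$ of a closed subgroup $N$ is an irreducible subgroup of finite index. We have $\ell N^\circ=N^\circ$ by dimension. Hence every component of $N$ contains a torsion point.

\begin{prop}\label{prop:subgroups}
Let $H\subset G$ be a connected closed subgroup. There are homomorphisms of formal groups $\sH\xrightarrow{i}\sG\xrightarrow{q}\sG'$ with the following properties.
\begin{itemize}
\item[(1)] They induce short exact sequences on Tate modules, on Lie algebras over $\EE$, and on $\EE$-points.
\item[(2)] The morphism $i$ is finite and maps $\sH(\EE)$ homeomorphically onto $H$.
\item[(3)] If $S\subset G$ is closed and $S+H=S$, then $q(S)$ is closed.
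\end{itemize}
If $\sG$ is a formal torus, then $\sH$ is a subtorus and a direct factor.
\end{prop}

\begin{proof}
We use the following results of Tate \cite[Prop.~1, Thm.~4, Prop.~12]{Tat67}. Formal groups are the same as connected $\ell$-divisible groups. The Tate module is a fully faithful functor from $\ell$-divisible groups over $\sO_E$ to Galois modules. A Galois stable $\Z_\ell$-direct summand of a Tate module is again the Tate module of an $\ell$-divisible group. By Cartier duality, so is the quotient.

We may assume that $H$ is defined over $E$. As $H$ is divisible, $H_\tors=L\otimes\Q_\ell/\Z_\ell$ for a Galois stable direct summand $L\subset T_\ell\sG$. So we obtain $\ell$-divisible groups $\sH\to\sG\to\sG'$ with Tate modules $L$, $T_\ell\sG$ and $T_\ell\sG/L$. If $\sG$ is a formal torus, then Galois acts on $T_\ell\sG$ by scalars, which gives the last assertion.

The Lie algebra over $E$ and the Dieudonn\'e isocrystal of the special fibre are exact functors of the rational Tate module. For the first this is the Hodge--Tate decomposition \cite[\S4]{Tat67}, and for the second it is the crystalline comparison theorem \cite[\S6]{Fon82}. So the slopes of $\sH$ and $\sG'$ occur among those of $\sG$, and both groups are connected. Together with \eqref{eq:log} this proves (1). By the Dieudonn\'e--Manin theorem, the sequence of geometric special fibres splits up to isogeny. Therefore $i$ is finite, and the special fibre of $\ker q$ has dimension $h=\dim\sH$.

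The torsion points are dense in $\sH(\EE)$, so $i(\sH(\EE))\subset H$. For the other inclusion let $x\in H$, which we may assume to be $E$-rational. Choose $x_n\in H$ with $\ell^nx_n=x$. The Galois conjugates of $x_n$ differ from $x_n$ by elements of $H_\tors$, which $q$ kills. So $q(x_n)\in\sG'(E)$ for all $n$, and $q(x)=0$ by \eqref{eq:rational}. This proves (2).

Write $\sG'=\Spf R'$. Choose $f_1,\ldots,f_h\in R$ which form a system of parameters on the special fibre of $\ker q$. The ring $R/(f_1,\ldots,f_h)$ is finite over the domain $R'$ and has dimension at least $\dim R'$, so it contains $R'$. Hence the zero set $Z\subset G$ of the $f_i$ maps onto $G'$ by a closed map. In (3) we have $q(S)=q(S\cap Z)$, which is closed.
\end{proof}

In particular, for a closed subgroup $N$ the set $\log N=\log N^\circ$ is a linear subspace of $V$, and $\exp v\in N^\circ$ for all small $v\in\log N$. Applying the proposition to $\langle S\rangle\subset G$ and then to $H_S\subset\langle S\rangle$ defines the formal group $\sG_S$ of Section~\ref{ss:main}, and shows that the core is closed.

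\begin{lem}\label{lem:core}
Let $S\subset G$ be irreducible and closed.
\begin{itemize}
\item[(1)] The core of $S$ is primitive. If $\sG_S=0$, then $S$ is quasi-linear.
\item[(2)] For an isogeny $a\colon\sG\to\sG'$ we have $H_{aS}=aH_S$ and $\langle aS\rangle=a\langle S\rangle$. So $a$ preserves primitivity. It identifies $\Gamma_S$ with $\Gamma_{aS}$.
\item[(3)] Every symmetry of $S$ induces a symmetry of its core.
\item[(4)] If $S$ is primitive and $a\in\End^0(\sG)$ vanishes on $\log D(E)$ for a chart $D$, then $a=0$.
\end{itemize}
\end{lem}

\begin{proof}
(1) The stabilizer of the core is the finite group $\Stab(S)/H_S$. Suppose that the core lies in a proper closed subgroup, with preimage $N\subsetneq\langle S\rangle$. Then $S$ lies in the closed subgroup $\Z\mu+N$, whose dimension is smaller than that of $\langle S\rangle$. This is impossible. If $\sG_S=0$, then $S=\mu+H_S$.

(2) The group $a^{-1}\Stab(aS)$ permutes the finitely many irreducible components of $a^{-1}(aS)=S+\ker a$. So it contains $\Stab(S)$ with finite index. This gives the first equality. The second holds because $a$ is a closed homomorphism. Finally $\log(aS)=a\log S$.

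(3) Write the symmetry as $\ell^{-n}a$ with $a$ an isogeny. Then $aS\subset\ell^nS+G_\tors$. By Lemma~\ref{lem:chart}(2) and equality of dimensions, $aS$ is a torsion translate of $\ell^nS$. By (2), $a$ preserves $H_S$ and $\langle S\rangle$. By Tate's theorem it induces an isogeny of $\sG_S$. The logarithm of the core is the image of $\log S$, and the claim follows.

(4) We may assume that $a\in\End(\sG)$. It maps $D(E)$ into $G_\tors$. By Lemma~\ref{lem:chart}(2) it maps $S$ to a single torsion point. So $S\subset\ker(\ell^na)$ for some $n$, and this closed subgroup must be $G$.
\end{proof}

\section{Linear vector fields}\label{sec:fields}

\noindent
In this section $S\subset G$ is an irreducible closed subset with finite stabilizer, and $P$, $K$, $D$ are as in Section~\ref{ss:charts}.

\subsection{Tangency}

For $v\in V$ let $\partial_v$ be the invariant vector field with $\partial_v\log=v$. It preserves $\fR$. For $\xi\in\End_{\EE}(V)$ we define an analytic vector field $\theta_\xi$ on $G$ by
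\[
(\theta_\xi f)(g)=(\partial_{\xi\log g}f)(g).
\]
We say that $\xi$ is {\it tangent} to $S$ if $\theta_\xi f$ vanishes on $S$ for all $f\in P$. This condition is $\EE$-linear in $\xi$. For small $t$, the integral curve of $\theta_\xi$ through $s$ is
\[
\Phi^\xi_t(s)=s+\exp\big((e^{t\xi}-1)\log s\big),
\]
since the logarithm of the right side is $e^{t\xi}\log s$.

\begin{lem}\label{lem:flow}\mbox{}
\begin{itemize}
\item[(1)] If $\xi$ is tangent to $S$, then $\Phi_t^\xi(D)\subset S$ for all small $t$.
\item[(2)] If $\partial_vP\subset P$, then $v=0$.
\end{itemize}
\end{lem}

\begin{proof}
In (1), $\theta_\xi$ restricts to a vector field on $D$. So for $f\in P$ and $s\in D$, all Taylor coefficients $(\theta_\xi^nf)(s)/n!$ of $t\mapsto f(\Phi^\xi_t(s))$ vanish. This series converges on a disc independent of $s$, because $\log$ is bounded on $D$. In (2) the same argument gives $S+\exp(tv)\subset S$ for small $t$. As the stabilizer is finite, $v=0$.
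\end{proof}

\begin{prop}\label{prop:rational}
If $\xi$ is tangent to $S$, then the coordinates of $\xi\circ\log$, restricted to $D$, lie in $K$.
\end{prop}

\begin{proof}
For $w\in V^\vee$ let $u_w\in\EE[[z_1,\ldots,z_d]]$ be the restriction of $w\circ\log$ to $D$. Its partial derivatives lie in $K$, since $d\log$ has coefficients in $R$. Let
\[
W=\{w\in V^\vee\mid u_w\in K\}.
\]
Choose a basis $w_1,\ldots,w_b$ of $V^\vee$ such that $w_{m+1},\ldots,w_b$ is a basis of $W$. Let $v_1,\ldots,v_b$ be the dual basis, and write $u_i=u_{w_i}$.

We claim that $1,u_1,\ldots,u_m$ are linearly independent over $K$. Otherwise there are $a_i\in K$, not all zero, with $\sum_{i\le m}a_iu_i\in K$. Choose them with as few non-zero $a_i$ as possible, and with one of them equal to $1$. Applying $\partial/\partial z_k$ gives $\sum_{i\le m}(\partial a_i/\partial z_k)u_i\in K$, which has fewer non-zero terms. So all partial derivatives of the $a_i$ vanish, and $a_i\in\EE$. Then $\sum_{i\le m}a_iw_i\in W$, a contradiction.

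For $f\in P$, tangency says that $\sum_{i=1}^bu_i\,\partial_{\xi v_i}f=0$ on $D$. The functions $\partial_{\xi v_i}f$ lie in $\fR$, and $u_i\in K$ for $i>m$. By the claim, $\partial_{\xi v_i}f\in P$ for $i\le m$. Lemma~\ref{lem:flow}(2) gives $\xi v_i=0$ for $i\le m$. Hence $\xi\circ\log=\sum_{i>m}u_i\,\xi v_i$ on $D$.
\end{proof}

\subsection{Monodromy}

The next proposition does not involve $S$. It holds for any formal group $\sG$ and any closed polydisc $D$.

\begin{prop}\label{prop:monodromy}
Let $\psi\colon D\times\A^1\to V$ be an analytic map with $\psi(s,0)=0$ for all $s$. There is a subgroup $M\subset G_\tors$ with the following properties.
\begin{itemize}
\item[(1)] Let $F$ be an analytic function on $D\times\A^1\times G$ such that $F(s,t,\exp\psi(s,t))=0$ for all $s\in D$ and all small $t$. Then $F(s,0,\mu)=0$ for all $s\in D$ and $\mu\in M$.
\item[(2)] If a closed subgroup $N\subset G$ contains $M$, then $\psi$ takes its values in $\log N$.
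\end{itemize}
\end{prop}

\begin{proof}
We work with rigid spaces over the completion of $\EE$. For $k\ge0$ let $\Delta_k=D\times\{|t|\le|\ell|^{-k}\}$. Choose an increasing sequence $n_k$ with $\ell^{n_k}\psi(\Delta_k)\subset B$. The space
\[
\{(s,t,g)\in\Delta_k\times G\mid\ell^{n_k}g=\exp(\ell^{n_k}\psi(s,t))\}
\]
is a finite \'etale torsor over $\Delta_k$ under the constant group $G[\ell^{n_k}]$. On it we have $\log g=\psi(s,t)$. Let $C_k$ be the connected component containing $D\times\{0\}\times\{0\}$, and let $M_k\subset G[\ell^{n_k}]$ be its stabilizer. Then $C_k\to\Delta_k$ is a Galois covering with group $M_k$, and its fibre over $t=0$ is $D\times\{0\}\times M_k$. We have $C_k\subset C_{k+1}$, hence $M_k\subset M_{k+1}$. Set $M=\bigcup_kM_k$.

For small $\epsilon$, the graph of $\exp\psi$ over $D\times\{|t|\le\epsilon\}$ is an open subspace of the smooth connected space $C_k$. So a function $F$ as in (1) vanishes on $C_k$ by the identity theorem. This proves (1).

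For (2), let $q\colon\sG\to\sG'$ be the quotient by $N^\circ$ from Proposition~\ref{prop:subgroups}, multiplied by a power of $\ell$ so that $q(N)=0$. The kernel of its differential $dq$ is $\log N$. The map $(s,t,g)\mapsto q(g)$ on $C_k$ is $M_k$-invariant, so it descends to $\Delta_k$. These maps glue to an analytic map $h\colon D\times\A^1\to G'$ with $h(s,0)=0$. The coordinates of $h$ are entire in $t$ and bounded by $1$, so they do not depend on $t$. Thus $h=0$, and $dq\circ\psi=\log h=0$.
\end{proof}

\begin{cor}\label{cor:nilpotent}
If $\xi$ is nilpotent and tangent to $S$, then $\xi$ vanishes on $\log D$.
\end{cor}

\begin{proof}
The map $\psi(s,t)=(e^{t\xi}-1)\log s$ is polynomial in $t$. By Lemma~\ref{lem:flow}(1), Proposition~\ref{prop:monodromy}(1) applies to $F(s,t,g)=f(s+g)$ for all $f\in P$. It gives $D+M\subset S$. Since $D$ is dense in $S$, we get $M\subset\Stab(S)$. The stabilizer is finite, so $\psi=0$ by Proposition~\ref{prop:monodromy}(2). Now take the coefficient of $t$.
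\end{proof}

\section{Symmetries of primitive subsets}\label{sec:main}

\subsection{Compactness}

\begin{prop}\label{prop:compact}
If $S$ is primitive, then $\Gamma_S$ is compact, and the automorphisms $\gamma$ of $\sG$ with $\gamma(S)=S$ form an open subgroup of it.
\end{prop}

\begin{proof}
As $\End(\sG)$ is a finite $\Z_\ell$-module, we may assume that all endomorphisms, as well as $S$ and a chart $D$, are defined over $E$. Let $\ell^m$ kill $\Stab(S)$. By \eqref{eq:rational} there is a closed polydisc $B'\subset V$ containing $\ell^{-m}\log\sG(E)$.

Call $s'\in S$ {\it general} if it lies in none of the proper closed subsets $S_\mu=S\cap(S-\mu)$, where $\mu\in G_\tors\setminus\Stab(S)$. Suppose that $s'$ is general and that $\log s'$ is $E$-rational. A Galois conjugate of $s'$ lies in $S$ and differs from $s'$ by a torsion point, which must belong to $\Stab(S)$. Hence $\ell^ms'\in\sG(E)$, and $\log s'\in B'$.

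Let $\gamma=\ell^{-n}a\in\Gamma_S$, with $a$ an isogeny. For $s\in D(E)$ choose $s'\in S$ with $\log s'=\gamma\log s$. This vector is $E$-rational. If $s'$ is not general, then $s$ lies in one of the countably many closed sets
\[
a^{-1}(\ell^nS_\mu+\mu'),\qquad\mu'\in G_\tors,
\]
whose dimensions are smaller than $\dim S$. By Lemma~\ref{lem:chart}(2) and continuity, $\gamma\log s\in B'$ for all $s\in D(E)$. Here $B'$ does not depend on $\gamma$. By Lemma~\ref{lem:core}(4), the function $a\mapsto\sup_{s\in D(E)}\|a\log s\|$ is a norm on $\End^0(\sG)$. So $\Gamma_S$ is bounded.

Since $\Gamma_S$ is a bounded group, its closure in $\End^0(\sG)$ is a compact subgroup of $\End^0(\sG)^\times$. The subgroup $\Aut(\sG)\subset\End^0(\sG)^\times$ is open, so $\Gamma_S\cap\Aut(\sG)$ has finite index in $\Gamma_S$. For $\gamma$ in this intersection, Lemma~\ref{lem:chart}(2) gives $\gamma(S)=S+\mu_\gamma$ with $\mu_\gamma$ torsion. Both $S$ and $\gamma(S)$ are defined over $E$, so $\ell^m\mu_\gamma$ lies in the finite group $\sG(E)_\tors$. Thus there are only finitely many sets $\gamma(S)$, and $\{\gamma\in\Aut(\sG)\mid\gamma(S)=S\}$ has finite index in $\Gamma_S$. This subgroup is closed in the compact group $\Aut(\sG)$, because $\gamma\mapsto\gamma(s)$ is $\ell$-adically continuous for every $s$. The proposition follows.
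\end{proof}

\subsection{Proof of the Main Theorem}

By Proposition~\ref{prop:compact}, $\Gamma_S$ is a compact $\ell$-adic Lie group. Let $\fg\subset\End^0(\sG)$ be its Lie algebra. By Lemma~\ref{lem:core}(2) we may at any time replace $S$ by its image under an isogeny. We then also choose a new chart $D$.

\medskip

\noindent{\it Step 1: the elements of $\fg$ are tangent to $S$.}
Let $\xi\in\fg$ and $s\in S$. For small $t\in\Z_\ell$, the element $e^{t\xi}$ is an automorphism which preserves $S$, by Proposition~\ref{prop:compact}. For small $t$ we also have $(e^{t\xi}-1)s\in\exp B$, so that $e^{t\xi}s=\Phi_t^\xi(s)$. For $f\in P$, differentiating $f(\Phi^\xi_t(s))=0$ at $t=0$ gives $(\theta_\xi f)(s)=0$.

\medskip

\noindent{\it Step 2: $\fg$ is commutative.}
Let $\fh\subset\End_{\EE}(V)$ be the $\EE$-span of $\fg$. All its elements are tangent to $S$. For a Levi decomposition $\fh=\mathfrak s\oplus\mathfrak r$ we have $[\fh,\fh]=\mathfrak s+[\fh,\mathfrak r]$. The semi-simple Lie algebra $\mathfrak s$ is spanned by nilpotent endomorphisms, and $[\fh,\mathfrak r]$ consists of nilpotent endomorphisms \cite[\S5.3]{Bou71}. By Corollary~\ref{cor:nilpotent}, $[\fh,\fh]$ vanishes on $\log D$. So $[\fg,\fg]=0$ by Lemma~\ref{lem:core}(4).

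\medskip

\noindent{\it Step 3: the decomposition of $\sG$.}
Let $\Lambda\subset\End^0(\sG)$ be the $\Q_\ell$-algebra generated by $\fg$. It is commutative and artinian. So the ideal $\fg\Lambda$ contains an idempotent $\varepsilon$ such that $(1-\varepsilon)\fg\Lambda$ is nilpotent. For large $n$, the identity components of the kernels of $\ell^n\varepsilon$ and $\ell^n(1-\varepsilon)$ define formal groups $\sG_0$ and $\sG_1$ whose product is isogenous to $\sG$. We may thus assume that $\sG=\sG_0\times\sG_1$ and that $\varepsilon$ is the projection to $\sG_1$. Each $\xi\in\fg$ is a pair $(\xi_0,\xi_1)$ with $\xi_0$ nilpotent.

Since $\varepsilon\in\Lambda\fg$, Proposition~\ref{prop:rational} shows that the coordinates of $\varepsilon\circ\log$ on $D$ lie in $K$. We apply Proposition~\ref{prop:bounded} and replace $S$ by $\ell^nS$. Now $S\subset G_0\times\exp B_1$, and $S^\flat$ is closed in $G_0\times V_1$ with finite fibres over $G_0$. For $s\in S$ we write $(x,y)=(x(s),y(s))$ for the corresponding point of $S^\flat$. By Lemma~\ref{lem:chart}(1), $D^\flat$ is dense in $S^\flat$.

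\medskip

\noindent{\it Step 4: the torus.}
Let $U\subset V_1$ be the span of $y(S)=\varepsilon\log S$. It is stable under $\fg$, since the span of $\log S$ is stable under $\Gamma_S$ and $\fg$ commutes with $\varepsilon$. Decompose $U=U_1\oplus\cdots\oplus U_k$ into the non-zero simultaneous generalized eigenspaces of $\fg$. Let $\lambda_i(\xi)$ be the eigenvalue of $\xi$ on $U_i$. Set $\sT_1=\Gm^k$, and let the $i$-th factor of $T_1$ act on $U_i$ by scalars. Then $G_0\times T_1$ acts on $G_0\times U$ by
\[
(g,\tau)*(x,y)=(x+g,\tau y).
\]
Let $N$ be the set of elements which map $S^\flat$ into itself. It is a subgroup because $G_0\times U$ is noetherian. It is closed, being cut out by the functions $(g,\tau)\mapsto f(x+g,\tau y)$, where $(x,y)\in S^\flat$ and $f$ lies in the ideal of $S^\flat$. It acts faithfully on $S^\flat$, as $y(S)$ spans $U$.

Both projections of $N$ have finite kernel. Indeed, the kernel of $N\to T_1$ embeds into $\Stab(S)$. The kernel of $N\to G_0$ acts faithfully on $U$ and preserves each of the finite fibres of $S^\flat\to G_0$, and finitely many of these fibres span $U$.

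Let $\sT$ be the formal group attached to $N^\circ$ by Proposition~\ref{prop:subgroups}, so that $T=N^\circ$. Its Tate module embeds into $T_\ell\sT_1=\Z_\ell(1)^k$, hence is a sum of copies of $\Z_\ell(1)$. By Tate's theorem $\sT$ is a formal torus. Let $j$ and $r$ be given by the two projections. Then $S$ is a helicoid for $\sT$.

\medskip

\noindent{\it Step 5: the flows are screw motions.}
Let $\xi\in\fg$. We regard $\lambda(\xi)=(\lambda_i(\xi))_i$ as an element of the Lie algebra of $T_1$. On $U$ we have $\xi_1=\lambda(\xi)+\nu$, with $\nu$ nilpotent and commuting with $T_1$. For $s\in D$ set
\[
\psi(s,t)=\big((e^{t\xi_0}-1)\log x(s),\ t\lambda(\xi)\big).
\]
This is polynomial in $t$, with values in the Lie algebra of $G_0\times T_1$. By Lemma~\ref{lem:flow}(1), for small $t$ we have
\begin{equation}\label{eq:flow}
\Phi^\xi_t(s)^\flat=\exp\psi(s,t)*(x(s),e^{t\nu}y(s))\in S^\flat .
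\end{equation}
We apply Proposition~\ref{prop:monodromy} to the formal group $\sG_0\times\sT_1$, the map $\psi$, and the functions
\[
F(s,t,g,\tau)=f\big(x(s)+g,\ \tau e^{t\nu}y(s)\big),
\]
where $f$ runs through the ideal of $S^\flat$. They are analytic on $D\times\A^1\times G_0\times T_1$, since $f$ is polynomial in its second argument and $\nu$ is nilpotent. By \eqref{eq:flow} and part (1) of the proposition, $M*D^\flat\subset S^\flat$. So $M\subset N$ by density. By part (2), $\psi$ takes its values in $\log N$.

As $N\to T_1$ has finite kernel, a vector of the linear space $\log N$ is determined by its second component. The second component of $\psi(s,t)$ is $t\lambda(\xi)$. Therefore
\[
\psi(s,t)=t\,v(\xi)
\]
for a vector $v(\xi)\in\log N$ which is independent of $s$ and $\Q_\ell$-linear in $\xi$. For small $t$ the point $\exp\psi(s,t)$ lies in $N^\circ$, so \eqref{eq:flow} gives $(x(s),e^{t\nu}y(s))\in S^\flat$. The fibres of $S^\flat\to G_0$ are finite, so $\nu y(s)=0$ for all $s\in D$. By density this holds on $S$, and $\nu=0$.

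\medskip

\noindent{\it Step 6: conclusion.}
Choose an open subgroup $\Gamma'\subset\Gamma_S$ all of whose elements have the form $\gamma=e^\xi$ with $\xi$ in a small neighbourhood of $0$ in $\fg$. If the neighbourhood is small enough, then $\gamma$ lies in $\Aut(\sG_0)\times\Aut(\sG_1)$ and preserves $S$, we have $\exp v(\xi)\in T$, and $\gamma s=\Phi_1^\xi(s)$ for all $s\in D$. Set $c(\gamma)=\exp v(\xi)$. By Step 5,
\[
(\gamma x,\gamma y)=c(\gamma)*(x,y)
\]
on $D^\flat$, hence on $S^\flat$. This is assertion (1). The group $T$ acts faithfully on $S$. So does $\Gamma'$, since $S$ lies in no proper closed subgroup. Therefore $c$ is an injective homomorphism.

By (1), the endomorphism $\gamma-1$ of $\sG_0$ is constant on $x(S)$. Since $\gamma'$ preserves $x(S)$, the endomorphism $(\gamma-1)(\gamma'-1)(1-\varepsilon)$ of $\sG$ vanishes on $S$. So it is zero, which is (2).

The nilpotent part of $\xi_1$ is a polynomial in $\xi_1$ over $\Q_\ell$, so it lies in $\End^0(\sG_1)$. Its restriction to $U$ is $\nu=0$, so it vanishes by Lemma~\ref{lem:core}(4). Thus $\gamma$ is semi-simple on $V_1$. Finally, a vector fixed by $\Gamma'$ is killed by $\fg$, hence by $\varepsilon$. This proves (3) and completes the proof of Theorem~\ref{thm:main}. \qed

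\subsection{Criteria for linearity}

\begin{lem}\label{lem:fixed}
In Theorem~\ref{thm:main}, if $\sG\ne0$, then $\Gamma'$ fixes a non-zero vector of $V$.
\end{lem}

\begin{proof}
If $\sG_0\ne0$, this follows from (2). If $\sG_0=0$, then $\sT=0$ because $j$ has finite kernel, and so $\Gamma'$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ql}]
Assume (1) and let $\sigma(S)=S$. Since $\sigma$ is a closed map, every irreducible component of $S$ is the image of a component. So $\sigma$ permutes the components. After passing to a power of $\sigma$ we may assume that $S$ is irreducible. By Lemma~\ref{lem:core}, $\sigma$ induces a symmetry of the core, and the core is primitive. If $\sG_S\ne0$, then by Lemma~\ref{lem:fixed} a power of $\sigma$ has the eigenvalue $1$ on the Lie algebra of $\sG_S$. This Lie algebra is a subquotient of $V$, which contradicts (1). So $\sG_S=0$ and $S$ is quasi-linear.

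Conversely, suppose that $\sigma^mv=v$ with $m>0$ and $0\ne v\in B$. The orbit of $\exp v$ is a finite invariant set containing no torsion point. It is not quasi-linear.
\end{proof}

The condition in the next corollary is modelled on the hypothesis of Chai's theorem \cite{Cha08}.

\begin{cor}\label{cor:groups}
For a subgroup $\Gamma\subset\Aut(\sG)$ the following are equivalent.
\begin{itemize}
\item[(1)] There are no connected closed subgroups $H\subsetneq H'$ of $G$ such that a subgroup of finite index in $\Gamma$ preserves both and acts trivially on $H'/H$.
\item[(2)] Every closed $\Gamma$-stable subset of $G$ is quasi-linear.
\end{itemize}
\end{cor}

\begin{proof}
Suppose that a component $S$ of a closed $\Gamma$-stable subset is not quasi-linear, so that $\sG_S\ne0$. By Lemma~\ref{lem:fixed}, a subgroup of finite index in $\Gamma$ preserves $S$ and fixes a non-zero vector $v$ in the Lie algebra of $\sG_S$. Its fixed points in $\langle S\rangle/H_S$ form a closed subgroup which contains $\exp(tv)$ for all small $t$. Let $H'$ be the identity component of the preimage of this subgroup, and let $H=H_S$. This pair violates (1).

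Conversely, let $H\subsetneq H'$ violate (1). Choose $g\in H'$ with $\log g\notin\log H$. Then $g+H$ has finitely many $\Gamma$-translates, and their union contains no torsion point.
\end{proof}

\begin{cor}\label{cor:finite}
Let $S\subset G$ be irreducible and closed, and let $\sigma\in\Gamma_S$. Then $\sigma$ has finite order on $\sG_S$ in each of the following cases.
\begin{itemize}
\item[(1)] No root of unity is a multiple root of the minimal polynomial of $\sigma$. This holds if $\sigma$ is semi-simple.
\item[(2)] All eigenvalues of $\sigma$ are roots of unity.
\item[(3)] The special fibre of $\sG$ has no multiplicative part.
\end{itemize}
\end{cor}

\begin{proof}
The hypotheses pass to powers of $\sigma$ and to the subquotient $\sG_S$. So we may assume that $S$ is primitive and that $\sigma\in\Gamma'$. It suffices to show that $c(\sigma)$ has finite order. In case (1), $\sigma$ is the identity on $\sG_0$ by Theorem~\ref{thm:main}(2), so $c(\sigma)\in\ker j$. In case (2), $\sigma$ has finite order on $V_1$ by Theorem~\ref{thm:main}(3). As $r(c(\sigma))=\sigma|_U$, a power of $c(\sigma)$ lies in $\ker r$. In case (3) we have $\sT=0$, since the slope of $\sT$ would otherwise occur in $\sG_0$.
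\end{proof}

\section{Torsion points and jumping loci}

\subsection{Manin--Mumford and Tate--Voloch}

\begin{lem}\label{lem:galois}
There is an element $\tau\in\Gal(\EE/E)$ none of whose eigenvalues on $T_\ell\sG$ is a root of unity.
\end{lem}

\begin{proof}
After enlarging $E$, the Galois group acts trivially on $G[\ell^2]$. Then $1$ is the only root of unity which can occur as an eigenvalue. Let $\mathbf H\subset\GL(T_\ell\sG\otimes\Q_\ell)$ be the Zariski closure of the image of Galois. It suffices to show that $\det(h-1)$ does not vanish identically on $\mathbf H$.

The representation $T_\ell\sG\otimes\Q_\ell$ is crystalline, and $0$ is not a slope of its isocrystal because $\sG$ is connected. Fontaine's functor $D_{\rm cris}$ is a fibre functor on the representations of $\mathbf H$, see \cite[\S\S5--6]{Fon82}. Let $m$ be a common denominator of the slopes. Multiplication by $\ell^{m\lambda}$ on the part of slope $\lambda$ is a tensor automorphism of $D_{\rm cris}$. Over $\EE$ this fibre functor is isomorphic to the forgetful one \cite[Thm.~3.2]{DM82}. We obtain an element of $\mathbf H(\EE)$ whose eigenvalues are the numbers $\ell^{m\lambda}\ne1$.
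\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mm}]
Let $\tau$ be as in Lemma~\ref{lem:galois}, and let $u^h+a_{h-1}u^{h-1}+\cdots+a_0\in\Z_\ell[u]$ be its characteristic polynomial on $T_\ell\sG$. As $a_0$ is a unit,
\[
\sigma(x_0,\ldots,x_{h-1})=\Big(x_1,\ldots,x_{h-1},-\sum_{i<h}a_ix_i\Big)
\]
is an automorphism of $\sG^h$. None of its eigenvalues is a root of unity. Let $p\colon\sG^h\to\sG$ be the first projection. Let $Z\subset G^h$ be the zero set of the ideal $I$ generated by all $f_i\circ p\circ\sigma^n$ with $n\in\Z$. Then $\sigma(Z)=Z$ and $p(Z)\subset S$. By Theorem~\ref{thm:ql},
\[
Z=\bigcup_{m=1}^{m_0}(\mu_m+H_m)
\]
with torsion points $\mu_m$ and connected closed subgroups $H_m$.

For $x\in G_\tors$ set $\tilde x=(x,\tau x,\ldots,\tau^{h-1}x)$. The Cayley--Hamilton theorem gives $\sigma^n\tilde x=\tau^n\tilde x$. Hence
\begin{equation}\label{eq:galois}
|f_i(p\sigma^n\tilde x)|=|\tau^nf_i(x)|=|f_i(x)|\quad\text{for all }n\in\Z.
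\end{equation}
In particular, $x\in S$ if and only if $\tilde x\in Z$. The closure of $p(Z)$ is quasi-linear, lies in $S$, and contains all torsion points of $S$. Torsion points are dense in any quasi-linear set, by Proposition~\ref{prop:subgroups}. This proves (1).

For (2), write $H_m=\ker q_m$ as in Proposition~\ref{prop:subgroups}. Consider the finitely many products $w=w_1\cdots w_{m_0}$, where $w_m$ is a coordinate of the map $z\mapsto q_m(z-\mu_m)$. They vanish on $Z$. The ring of $G^h$ is Jacobson, so there is an $n_0$ with $w^{n_0}\in I$ for all of them. The elements of this ring are bounded functions. So by \eqref{eq:galois} there is a constant $C$ such that
\[
|w(\tilde x)|^{n_0}\le C\max_i|f_i(x)|
\]
for all $w$ and all $x\in G_\tors$. If $x\notin S$, then each $q_m(\tilde x-\mu_m)$ is a non-zero torsion point. It therefore has a coordinate of absolute value greater than $|\ell|^2$. So $|w(\tilde x)|\ge|\ell|^{2m_0}$ for a suitable $w$, and (2) follows.
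\end{proof}

\begin{rmk}
It follows that two formal group laws of finite height on the same polydisc coincide if their common torsion points are dense. Indeed, the diagonal in their product is then a torsion translate of a subgroup, and it contains $0$. In dimension one this is a theorem of Berger \cite{Ber18}; see \cite{ASS23} for work in higher dimension.
\end{rmk}

\subsection{Jumping loci}

\begin{proof}[Proof of Theorem~\ref{thm:jump}]
Descend $X$ to a finite field over which Frobenius fixes the class of $\sF$. Let $\sigma$ be the automorphism of $\sG$ induced by Frobenius. The set $\Sigma^i(\sF,j)$ is closed and $\sigma$-invariant \cite[Sec.~6.1]{EK21}.

Let $X'\to X$ be the normalization and let $X^{\rm reg}$ be the regular locus of $X_{\rm red}$. The group $H^1(X',\QQl)$ embeds into $H^1(X^{\rm reg},\QQl)$, whose weights are at least $1$ by \cite[Cor.~3.3.5]{Del80}. By cohomological descent, the kernel of $H^1(X,\QQl)\to H^1(X',\QQl)$ is a subquotient of $H^0(X'\times_XX',\QQl)$, on which Frobenius has finite order. So this kernel is the weight zero part $W_0V$, the automorphism $\sigma$ has finite order on it, and no eigenvalue of $\sigma$ on $V/W_0V$ is a root of unity.

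Let $S$ be an irreducible component of $\Sigma^i(\sF,j)$. By Corollary~\ref{cor:finite}(1), a power of $\sigma$ preserves $S$ and is the identity on $\log\langle S\rangle/\log H_S$. Taking generalized eigenspaces gives $\log\langle S\rangle\subset\log H_S+W_0V$. Subtori are determined by their Lie algebras, so $\langle S\rangle\subset H_S+W_0G$. Choose a torsion point $\mu$ with $S-\mu\subset\langle S\rangle$ and set $Z=(S-\mu)\cap W_0G$. Then $S=\mu+H_S+Z$.
\end{proof}

\end{document}
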